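\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}

\title[A renewal theorem for first-passage percolation]
{A renewal theorem for first-passage percolation and the size of the boundary at all times}
\author{Claude}
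\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2018, Damron, Hanson and Lam showed that the ball of radius $t$ in first-passage percolation on $\Z^d$ has a boundary of order $t^{d-1}$ for most times $t$. For all large times, they obtained a bound with a logarithmic loss under an unproved curvature hypothesis. In this article, for weights with an exponential moment, we will remove the exceptional times, the logarithmic loss and the curvature hypothesis in every dimension. We also find the asymptotic number of vertices reached in a time window whose length tends to infinity arbitrarily slowly. In the plane, for weights with an almost everywhere continuous density, we will show that the law of the passage time is asymptotically shift invariant in total variation. This leads to an almost sure analogue of Blackwell's renewal theorem for windows of fixed length, and to an asymptotic formula for the perimeter of the Eden cluster.
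\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\ge2$, and attach independent nonnegative weights $t_e$ with a common law to the nearest-neighbour edges of $\Z^d$. The passage time $T(x,y)$ is the infimum of the total weights of the paths from $x$ to $y$. Put $T(x)=T(0,x)$ and
\[
B(t)=\{x\in\Z^d:T(x)\le t\},\qquad N(t)=\#B(t).
\]
Let $\partial B(t)$ be the set of edges with exactly one endpoint in $B(t)$. We always assume that
\begin{equation}\label{eq:assumption}
\P(t_e=0)<p_c(d),\qquad \E e^{\alpha t_e}<\infty\quad\text{for some }\alpha>0,
\end{equation}
where $p_c(d)$ is the critical probability of bond percolation. Then there is a norm $g$ on $\R^d$ with $T(nx)/n\to g(x)$ almost surely for $x\in\Z^d$. Let $\cB$ be its closed unit ball, and let $v=\Vol(\cB)$. The shape theorem of Richardson \cite{Richardson}, Cox and Durrett \cite{CD} and Kesten \cite{Kesten86} says that $B(t)/t$ approaches $\cB$. In particular, almost surely,
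\begin{equation}\label{eq:shape}
N(t)\sim vt^d.
\end{equation}
See \cite{ADH} for an account of the subject.

The shape theorem does not determine the order of $\#\partial B(t)$. In 2015, Bouch \cite{Bouch} studied the expected perimeter in Eden's growth model \cite{Eden}, which corresponds to exponential weights. In 2018, Damron, Hanson and Lam \cite{DHL} proved, under a weak moment condition, that $\#\partial B(t)$ has order $t^{d-1}$ for most times $t$. To treat all times, they assumed that $\cB$ has uniformly positive curvature, which is an unproved hypothesis, and they obtained
\begin{equation}\label{eq:DHL}
\#\partial B(t)\le(\log t)^Ct^{d-1}
\end{equation}
for all large $t$. This left open whether exceptional times really occur. Our first result shows that they do not.

\begin{theorem}\label{thm:boundary}
Assume \eqref{eq:assumption}. There are constants $c,C>0$ such that, almost surely, for all sufficiently large $t$,
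\[
ct^{d-1}\le\#\partial B(t)\le Ct^{d-1}.
\]
\end{theorem}

Theorem~\ref{thm:boundary} is tied to the question of whether \eqref{eq:shape} may be differentiated, that is, whether
\begin{equation}\label{eq:blackwell}
N(t+h)-N(t)\sim dv\,h\,t^{d-1}.
\end{equation}
For $d=1$ and fixed $h$, the corresponding statement for expectations is Blackwell's renewal theorem \cite{Blackwell}. For $d\ge2$, the rates of convergence of Kesten \cite{Kesten93} and Alexander \cite{Alexander} give \eqref{eq:blackwell} when $t^{1/2+\ve}\le h=o(t)$. Even the conjectured planar fluctuation exponent would, used in this way, only reach $h\ge t^{1/3+\ve}$. We will prove that it is enough for $h$ to tend to infinity.

\begin{theorem}\label{thm:windows}
Assume \eqref{eq:assumption}. There is a constant $C$ such that, almost surely, for all sufficiently large $t$ and all $1\le h\le t^{2/3}$,
\[
\bigl|N(t+h)-N(t)-dv\,h\,t^{d-1}\bigr|\le Ch^{19/20}t^{d-1}.
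\]
\end{theorem}

For fixed $h$, formula \eqref{eq:blackwell} needs a further hypothesis, as integer weights show. We will use the following one:
\begin{equation}\label{eq:density}
\text{the law of $t_e$ has a density which is continuous almost everywhere.}
\end{equation}

\begin{theorem}\label{thm:renewal}
Let $d=2$, and assume \eqref{eq:assumption} and \eqref{eq:density}. Then, almost surely, for every $h>0$,
\[
\lim_{t\to\infty}\frac{N(t+h)-N(t)}{t}=2vh.
\]
\end{theorem}

In Eden's model one starts with $E_1=\{0\}$. The set $E_{n+1}$ is obtained from $E_n$ by choosing an edge of $\partial E_n$ uniformly at random and adding its outer endpoint. These sets are distributed as the successive values of $B(t)$ for exponential weights of mean one. By Theorem~\ref{thm:boundary} and \eqref{eq:shape}, the perimeter $\#\partial E_n$ has order $n^{1-1/d}$ for all large $n$. In the plane we obtain more.

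\begin{corollary}\label{cor:eden}
Let $d=2$, and let the weights be exponential with mean one. Then, almost surely,
\[
\#\partial B(t)\sim2vt\qquad\text{and}\qquad\#\partial E_n\sim2\sqrt{vn}.
\]
\end{corollary}

The step from Theorem~\ref{thm:windows} to Theorem~\ref{thm:renewal} rests on shift invariance. For a single passage time it takes the following form.

\begin{theorem}\label{thm:shift}
Let $d=2$, and assume \eqref{eq:density}. There is a constant $C$ such that, for $|x|\ge2$, $\delta>0$ and every Borel set $I\subset\R$,
\[
\bigl|\P(T(x)\in I+\delta)-\P(T(x)\in I)\bigr|\le\frac{C(1+\delta)}{\sqrt{\log|x|}}.
\]
In particular, $T(x)$ becomes equidistributed modulo any fixed $m>0$ as $|x|\to\infty$.
\end{theorem}

Planar passage times are known to fluctuate on a scale of at least $\sqrt{\log|x|}$. This is due to Pemantle and Peres \cite{PP} for exponential weights, and to Chatterjee \cite{Chatterjee}, Bates and Chatterjee \cite{BC}, and Damron, Hanson, Houdr\'e and Xu \cite{DHHX} for more general laws. The result closest to Theorem~\ref{thm:shift} is that of Elboim \cite{Elboim}, who proved for a class of absolutely continuous laws that an interval of unit length has probability $O(1/\sqrt{\log|x|})$.

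Our proofs use two known devices. The first is Kneser's inequality \cite{Kneser}: the surface area of the $r$-neighbourhood of a set grows no faster than $r^{d-1}$, whatever the set is. We regard $B(t)$ as an approximate $s$-neighbourhood of $B(t-s)$ and use this inequality to compare a time window with a longer one. Each comparison loses a factor close to $1$, and the losses are summable over the scales. The difficulty is that the approximation fails at a positive proportion of all vertices when $s$ is bounded. We bound the number of such vertices on the front in terms of the very quantity that we wish to estimate. The second device is the perturbation of Mermin--Wagner type which adds about $1/|e|$ to the weight of the edge $e$; see \cite{Pfister} for spin systems and \cite{Chatterjee,Elboim} for passage times. We combine it with the concavity of $T$ in the weights to move $T$ by a prescribed amount. We do not prove Theorem~\ref{thm:renewal} for $d\ge3$, where this perturbation is too costly.

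Section~\ref{sec:prelim} collects the preliminaries. In Section~\ref{sec:bad}, we will count the bad vertices near the front, and in Section~\ref{sec:windows} we will compare windows of different lengths. Theorems~\ref{thm:boundary} and \ref{thm:windows} are proved in Section~\ref{sec:proof1}. Section~\ref{sec:shift} treats shift invariance and contains the proof of Theorem~\ref{thm:shift}. Theorem~\ref{thm:renewal} and Corollary~\ref{cor:eden} are proved in Section~\ref{sec:proof2}. We end with some problems.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ and the constants implied by $O(\cdot)$ and $\ll$ are positive and deterministic. Unless stated otherwise, they depend only on $d$ and the law of $t_e$. A statement holds \emph{eventually} if, almost surely, it holds for all sufficiently large real $t$. Put $\kappa=g(e_1)$, so that $g(\xi)\le\kappa\|\xi\|_1$. For a closed set $U\subset\R^d$, write $U^r=U+r\cB$ and
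\[
N_U(a,b)=\#\{x\in U\cap\Z^d:a<T(x)\le b\}.
\]
A subscript $U$ is omitted when $U=\R^d$. Finally, let
\[
M(t)=\sup_{\tau\le t}N(\tau-1,\tau).
\]

\subsection{Good vertices}

We need the following consequence of Kesten's concentration inequality \cite{Kesten93} and Alexander's bound $0\le\E T(x)-g(x)\ll|x|^{1/2}\log(2+|x|)$ from \cite{Alexander}; see also \cite[Chapter 3]{ADH}.

\begin{theorem}[Kesten, Alexander]\label{thm:KA}
Under \eqref{eq:assumption}, for every $x\in\Z^d$,
\[
\P\bigl(|T(x)-g(x)|>|x|^{3/5}\bigr)\le C\exp(-c|x|^{1/10}).
\]
\end{theorem}

By the Borel--Cantelli lemma, every ball $B(t)$ is finite, and eventually
\begin{equation}\label{eq:inclusion}
(t-t^{2/3})\cB\cap\Z^d\subset B(t)\subset(t+t^{2/3})\cB .
\end{equation}
Hence, eventually,
\begin{equation}\label{eq:volume}
N(t)=vt^d+O(t^{d-1/3}).
\end{equation}

Fix an integer $K$ with $4\cB\subset[-K,K]^d$. For a positive integer $s$, put
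\[
w=w(s)=s^{2/3},\qquad Q_s(x)=x+[-Ks,Ks]^d.
\]
Let $T_{Q_s(x)}$ be the passage time along paths contained in $Q_s(x)$. A vertex $x$ is called \emph{$s$-good} if
\[
|T_{Q_s(x)}(y,x)-g(y-x)|\le w\qquad\text{for all }y\in\Z^d\text{ with }g(y-x)\le2s,
\]
and \emph{$s$-bad} otherwise. This depends only on the edges in $Q_s(x)$. We only consider $s\ge s_*$, where $s_*$ is a large constant. In particular, $(d+1)\kappa\le w\le s/100$.

\begin{lemma}\label{lem:good}
We have $\P(x\text{ is $s$-bad})\le\exp(-s^c)$ for $s\ge s_*$.
\end{lemma}

\begin{proof}
Let $g(y-x)\le4s$. If $|y-x|\ge\sqrt s$, then Theorem~\ref{thm:KA} gives
\[
\P\bigl(|T(y,x)-g(y-x)|>w\bigr)\le C\exp(-cs^{1/20}).
\]
If $|y-x|<\sqrt s$, the same bound follows from the exponential moment, applied to a fixed path with $O(\sqrt s)$ edges. Thus, outside an event of probability $\exp(-s^c)$, we have $|T(y,x)-g(y-x)|\le w$ for all these $y$. A path from $x$ which leaves $Q_s(x)$ visits a vertex $y$ with $3s\le g(y-x)\le4s$, so its weight is then at least $3s-w>2s+w$. Consequently $T_{Q_s(x)}(y,x)=T(y,x)$ whenever $g(y-x)\le2s$, and $x$ is $s$-good.
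\end{proof}

\subsection{The exploration order}

List the vertices as $z_0=0,z_1,z_2,\dots$ by Dijkstra's algorithm. That is, $z_{k+1}$ is the vertex $z\notin\{z_0,\dots,z_k\}$ which minimizes $T(z_j)+t_{z_jz}$ over the edges $z_jz$ with $j\le k$, with ties broken by a fixed rule. Then $T(z_k)$ is nondecreasing, and every vertex is listed, because the balls are finite.

Let $\mathcal E$ be either the family of all single edges or an infinite family of disjoint translates of a finite set of edges. We order its members by the first index $k$ for which $z_k$ is an endpoint of one of their edges, again breaking ties by a fixed rule.

\begin{lemma}\label{lem:order}
Taken in this order, the weight configurations of the members of $\mathcal E$ are independent, and each has the product law. Consequently, if a property of a configuration has probability $p$, if $I$ is a fixed finite interval of indices and $\lambda>0$, then
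\begin{equation}\label{eq:chernoff}
\P\bigl(\text{more than }2p|I|+\lambda\text{ members with index in $I$ have the property}\bigr)\le e^{-\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Fix distinct $F_1,\dots,F_j\in\mathcal E$. The algorithm consults no weight in $F_j$ until it has listed an endpoint of an edge of $F_j$. Therefore the event that the order begins with $F_1,\dots,F_j$ does not depend on the weights in $F_j$. Given this event and the weights in $F_1,\dots,F_{j-1}$, the weights in $F_j$ thus have the product law. This proves the first assertion. The count $S$ in \eqref{eq:chernoff} satisfies $\E e^S\le e^{(e-1)p|I|}$, and Markov's inequality gives the second.
\end{proof}

\subsection{Kneser's inequality}

For a nonempty finite set $A\subset\R^d$, put
\begin{equation}\label{eq:rho}
\rho(\xi)=\min_{y\in A}g(\xi-y),\qquad V_U(a,b)=\Vol\{\xi\in U:a<\rho(\xi)\le b\}.
\end{equation}
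The next lemma is a localized form of the inequality in \cite{Kneser}, for an arbitrary norm.

\begin{lemma}\label{lem:kneser}
If $0\le a'<b'\le a<b$ and $U$ is closed, then
\[
\frac{V_U(a,b)}{b^d-a^d}\le\frac{V_{U^{b-a'}}(a',b')}{(b')^d-(a')^d}.
\]
\end{lemma}

\begin{proof}
Order the points of $A$, and let $C_y$ be the set of $\xi$ for which $y$ is the first nearest point of $A$. If $\xi\in C_y$ and $\xi'$ lies on the segment from $y$ to $\xi$, then for every $y'\in A$,
\[
g(\xi'-y')\ge g(\xi-y')-g(\xi-\xi')\ge g(\xi-y)-g(\xi-\xi')=g(\xi'-y).
\]
The second inequality is strict if $y'$ precedes $y$. Thus $\xi'\in C_y$.

Write Lebesgue measure in polar coordinates as $r^{d-1}\,dr\,\sigma(d\zeta)$, where $\zeta\in\partial\cB$. Then
\[
V_U(a,b)=\int_a^b r^{d-1}\beta_U(r)\,dr,\qquad
\beta_U(r)=\sum_{y\in A}\sigma\{\zeta:y+r\zeta\in U\cap C_y\}.
\]
By the first paragraph, $\beta_U(r)\le\beta_{U^{b-a'}}(r')$ whenever $a'<r'\le r\le b$. The lemma follows by averaging over $r\in(a,b]$ and $r'\in(a',b']$.
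\end{proof}

\section{Bad vertices near the front}\label{sec:bad}

Let $H_s(x)=\min\{T(y):y\in Q_s(x)\cap\Z^d\}$ be the time at which $Q_s(x)$ is first reached. Define
\[
W_s(t)=\#\{x:\ x\text{ is $s$-bad},\ H_s(x)\le t,\ T(x)>t-2s\}.
\]

\begin{lemma}\label{lem:bad}
Eventually, for all integers $s_*\le s\le t$,
\[
W_s(t)\le\frac{M(t)}s+(\log t)^C.
\]
\end{lemma}

\begin{proof}
Put $n=\lceil t\rceil$. By \eqref{eq:inclusion}, all the cubes $Q_s(x)$ with $s\le n$ and $H_s(x)\le n$ lie in a box $[-Cn,Cn]^d$. By the Borel--Cantelli lemma, \eqref{eq:assumption} and Lemma~\ref{lem:good}, we may suppose that every weight in this box is at most $(\log n)^2$, and that the box contains no $s$-bad vertex with $s>(\log n)^C$. Hence it suffices to treat $s\le(\log n)^C$.

Let $Z_s(x)$ be the sum of the weights in $Q_s(x)$, so that $T(x)\le H_s(x)+Z_s(x)$. If $x$ is counted by $W_s(t)$, then there is an integer $k\ge0$ with
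\begin{equation}\label{eq:k}
t-k-1<H_s(x)\le t-k,\qquad Z_s(x)+2s>k.
\end{equation}
In particular, $k\le(\log n)^C$, after enlarging $C$. Put
\[
p_{s,k}=\P\bigl(x\text{ is $s$-bad and }Z_s(x)+2s>k\bigr).
\]
The Cauchy--Schwarz inequality and Lemma~\ref{lem:good} give
\[
\sum_{k\ge0}p_{s,k}\le\E\bigl[(Z_s(x)+2s+1)\one_{\{x\text{ is $s$-bad}\}}\bigr]\ll s^d\exp(-s^c/2).
\]

Split $\Z^d$ into its residue classes modulo $m=2Ks+1$. The cubes centred in one class are disjoint, and we order them as in Lemma~\ref{lem:order}. Those satisfying the first condition in \eqref{eq:k} occupy an interval of indices in $[1,Cn^d]$. The length of this interval is at most $M(t)$, since each of these cubes contains a vertex reached in $(t-k-1,t-k]$.

Apply \eqref{eq:chernoff} with $\lambda=(\log n)^2$ to all $s,k\le(\log n)^C$, all classes, and all intervals of indices in $[1,Cn^d]$. There are $n^{O(1)}$ choices, so almost surely none of the exceptional events occurs once $n$ is large. It follows that
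\[
W_s(t)\le m^d\sum_{0\le k\le(\log n)^C}\bigl(2p_{s,k}M(t)+(\log n)^2\bigr).
\]
If $s_*$ is large enough, then $2m^d\sum_kp_{s,k}\le1/s$, and the lemma follows.
\end{proof}

\section{Comparison of time windows}\label{sec:windows}

\subsection{From passage times to volumes}

Let $u\ge0$, and define $\rho$ and $V_U$ by \eqref{eq:rho} with $A=B(u)$.

\begin{lemma}\label{lem:local}
Let $x\notin A$ be $s$-good. Then
\begin{equation}\label{eq:lower}
T(x)\ge u+\min\{\rho(x),2s\}-w-\kappa.
\end{equation}
If $\rho(x)\le2s$, then also
\begin{equation}\label{eq:upper}
T(x)\le u+\rho(x)+w.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{eq:upper}, go to $x$ through a nearest point of $A$. For \eqref{eq:lower}, put $r=\min\{\rho(x),2s\}$. Since $T(x)>u$, we may assume that $r>\kappa$. Follow any path from $0$ to $x$ backwards until the first vertex $z$ with $g(z-x)\ge r-\kappa$. Such a vertex exists because $0\in A$. We have $g(z-x)<r$, so $z\notin A$, and the part of the path from $z$ to $x$ lies in $Q_s(x)$. The weight of the path is therefore at least $T(z)+T_{Q_s(x)}(z,x)\ge u+r-\kappa-w$.
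\end{proof}

\begin{lemma}\label{lem:sandwich}
If $s/2\le a<b\le3s/2$ and $U$ is closed, then
\begin{align}
N_U(u+a,u+b)&\le V_{U^w}(a-2w,b+2w)+W_s(u+b),\label{eq:NV}\\
V_U(a+2w,b-2w)&\le N_{U^w}(u+a,u+b)+W_s(u+b).\label{eq:VN}
\end{align}
\end{lemma}

\begin{proof}
The $s$-bad vertices counted on the left of \eqref{eq:NV} are also counted by $W_s(u+b)$. For an $s$-good one, Lemma~\ref{lem:local} gives $a-w<\rho(x)\le b+w+\kappa$. Since $(d+1)\kappa\le w$, the unit cube $x+[0,1)^d$ lies in $U^w\cap\{a-2w<\rho\le b+2w\}$. This proves \eqref{eq:NV}.

Now let $\xi\in U$ satisfy $a+2w<\rho(\xi)\le b-2w$, and let $x\in\Z^d$ satisfy $\xi\in x+[0,1)^d$. Then $x\in U^w$ and $a+w+\kappa<\rho(x)\le b-w$. If $x$ is $s$-good, then $u+a<T(x)\le u+b$ by Lemma~\ref{lem:local}. If $x$ is $s$-bad, it is counted by $W_s(u+b)$, because $x\notin A$ and $Q_s(x)$ meets $A$. This proves \eqref{eq:VN}.
\end{proof}

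\subsection{From one scale to the next}

Put
\[
D_U(t,h)=\frac{N_U(t,t+h)}h,\qquad R(\tau,h)=\frac{M(\tau)}{h^2}+\frac{(\log\tau)^C}h,
\]
where $C$ is the constant of Lemma~\ref{lem:bad}.

\begin{proposition}\label{prop:step}
There is a constant $h_*$ such that eventually the following holds. For all $h_*\le h\le t^{0.72}$ and all closed $U$, with $s=\lceil h^{4/3}\rceil$ and $h'=h^{10/9}$, we have
\begin{align}
D_U(t,h)&\le(1+Ch^{-1/9})D_{U^s}(t-h',h')+CR(t+h,h),\label{eq:back}\\
D(t,h)&\ge(1-Ch^{-1/9})D(t+h,h')-CR(2t,h),\label{eq:forward}\\
D_U(t,h)&\le C\,\frac{\Vol(U^{2s})}s+CR(t+h,h).\label{eq:crude}
\end{align}
\end{proposition}

\begin{proof}
Take $u=t-s$, which is positive for large $t$. Note that
\begin{equation}\label{eq:ratios}
w/h\ll h^{-1/9},\qquad h'/s\le h^{-2/9}.
\end{equation}
By Lemma~\ref{lem:bad}, the quantities $W_s(t)$ and $W_s(t+h)$ are at most $hR(t+h,h)$, and $W_s(t+h+h')\le hR(2t,h)$.

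First, \eqref{eq:NV} gives
\begin{equation}\label{eq:first}
N_U(t,t+h)\le V_{U^w}(s-2w,s+h+2w)+W_s(t+h).
\end{equation}
Apply Lemma~\ref{lem:kneser} with $(a',b')=(s-h'+2w,s-2w)$. By \eqref{eq:ratios}, the volume in \eqref{eq:first} is at most
\[
(1+Ch^{-1/9})\frac h{h'}\,V_{U^{w+h+h'}}(s-h'+2w,s-2w).
\]
Since $2w+h+h'\le s$, it follows from \eqref{eq:VN} that the last volume is at most $N_{U^s}(t-h',t)+W_s(t)$. This proves \eqref{eq:back}. If we apply Lemma~\ref{lem:kneser} with $(a',b')=(s/2,3s/4)$ instead, then the volume in \eqref{eq:first} is $O\bigl((h/s)\Vol(U^{2s})\bigr)$, which proves \eqref{eq:crude}.

Finally, by \eqref{eq:NV}, Lemma~\ref{lem:kneser} and \eqref{eq:VN} in turn,
\begin{align*}
N(t+h,t+h+h')-W_s(t+h+h')&\le V(s+h-2w,s+h+h'+2w)\\
&\le(1+Ch^{-1/9})\frac{h'}h\,V(s+2w,s+h-2w)\\
&\le(1+Ch^{-1/9})\frac{h'}h\bigl(N(t,t+h)+W_s(t+h)\bigr).
\end{align*}
Rearranging gives \eqref{eq:forward}.
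\end{proof}

\section{Proof of Theorems~\ref{thm:boundary} and \ref{thm:windows}}\label{sec:proof1}

We may assume that $h_*\ge512$ and that $Ch_*^{-1/9}\le1/2$ in Proposition~\ref{prop:step}. For $h\ge h_*$, define
\begin{equation}\label{eq:scales}
h_0=h,\qquad h_{j+1}=h_j^{10/9}.
\end{equation}
Then $h_{j+1}\ge2h_j$, and hence
\begin{equation}\label{eq:sums}
\sum_{j\ge0}h_j^{-1/9}\ll h^{-1/9},\qquad\sum_{j\ge0}R(\tau,h_j)\le2R(\tau,h).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:windows}]
Let $h_*\le h\le t^{2/3}$, and let $k$ be the first index with $h_k>t^{7/10}$. Then $h_k\le t^{7/9}$. By \eqref{eq:volume}, eventually, for all $t'$ with $|t'-t|\le2t^{7/9}$,
\begin{equation}\label{eq:top}
D(t',h_k)=dvt^{d-1}\bigl(1+O(t^{-1/30})\bigr).
\end{equation}
Apply \eqref{eq:back} with the lengths $h_0,\dots,h_{k-1}$ in turn. The starting time moves by at most $2t^{7/9}$ in total, and every window that occurs ends no later than $t+h$. By \eqref{eq:sums} and \eqref{eq:top},
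\begin{equation}\label{eq:D-upper}
D(t,h)\le dvt^{d-1}\bigl(1+Ch^{-1/9}+Ct^{-1/30}\bigr)+CR(t+h,h).
\end{equation}
Iterating \eqref{eq:forward} in the same way gives
\begin{equation}\label{eq:D-lower}
D(t,h)\ge dvt^{d-1}\bigl(1-Ch^{-1/9}-Ct^{-1/30}\bigr)-CR(2t,h).
\end{equation}

It remains to bound $M$. In \eqref{eq:D-upper}, take for $h$ a constant with $C/h\le1/2$, and put $\tau=t+h$. Since $N(\tau-1,\tau)\le hD(t,h)$, there is almost surely a finite $\tau_0$ such that
\[
N(\tau-1,\tau)\le C'\tau^{d-1}+\tfrac12M(\tau)\qquad(\tau\ge\tau_0),
\]
where $C'$ is deterministic. Taking the supremum over $\tau\le t$, we get
\[
M(t)\le\max\bigl\{M(\tau_0),\ C't^{d-1}+\tfrac12M(t)\bigr\}.
\]
As $M(t)\le N(t)$ is finite, we conclude that eventually
\begin{equation}\label{eq:M}
M(t)\le2C't^{d-1}.
\end{equation}
Thus $R(2t,h)\ll t^{d-1}/h$. Also $t^{-1/30}\le h^{-1/20}$. The theorem now follows from \eqref{eq:D-upper} and \eqref{eq:D-lower} when $h\ge h_*$, and from \eqref{eq:M} when $1\le h<h_*$.
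\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
By \eqref{eq:inclusion}, at least $ct^{d-1}$ lattice lines parallel to $e_1$ meet $B(t)$. Each of them contains an edge of $\partial B(t)$. This gives the lower bound.

For the upper bound, put $n=\lceil t\rceil$. If $e\in\partial B(t)$ and its endpoint $x\in B(t)$ satisfies $t-k-1<T(x)\le t-k$, then $t_e>k$. As in the proof of Lemma~\ref{lem:bad}, eventually this forces $k\le(\log n)^2$. Order the edges as in Lemma~\ref{lem:order}. Those whose first endpoint is reached in $(t-k-1,t-k]$ occupy an interval of indices in $[1,Cn^d]$ of length at most $2dM(t)$. By \eqref{eq:chernoff} with $\lambda=(\log n)^2$, a union bound over $k$ and over the intervals, and the Borel--Cantelli lemma, eventually
\[
\#\partial B(t)\le\sum_{0\le k\le(\log n)^2}\bigl(4dM(t)\P(t_e>k)+(\log n)^2\bigr)\ll M(t)+(\log n)^4.
\]
The upper bound follows from \eqref{eq:M}.
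\end{proof}

In Section~\ref{sec:proof2} we will also need a localized form of \eqref{eq:M}.

\begin{proposition}\label{prop:local}
For every $\ve>0$ there are a constant $C_\ve\ge1$ and arbitrarily large integers $\ell$ with the following property. Eventually, for all closed $U$,
\[
N_U(t,t+1)\le C_\ve\frac{\Vol(U^\ell)}\ell+\ve t^{d-1}.
\]
\end{proposition}

\begin{proof}
Fix $h\ge h_*$ and $k\ge1$. With the notation \eqref{eq:scales}, put $s_j=\lceil h_j^{4/3}\rceil$ and $\ell=3s_k$. Then $s_0+\dots+s_{k-1}\le s_k$. Apply \eqref{eq:back} with the lengths $h_0,\dots,h_{k-1}$, and then apply \eqref{eq:crude} with the length $h_k$. By \eqref{eq:sums} and \eqref{eq:M}, eventually
\[
N_U(t,t+1)\le hD_U(t,h)\le Ch\frac{\Vol(U^\ell)}\ell+\frac{Ct^{d-1}}h+C(\log t)^C,
\]
where $C$ does not depend on $h$ or $k$. It suffices to choose $h\ge2C/\ve$.
\end{proof}

\section{Shift invariance in the plane}\label{sec:shift}

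From now on $d=2$, and $t_e$ has a density $f$ which is continuous almost everywhere.

\subsection{A smooth component of the weights}

For $b>0$, put
\[
q(y)=\frac1b\cos^2\Bigl(\frac{\pi y}{2b}\Bigr)\one_{\{|y|<b\}},\qquad f_b(y)=\inf_{|y'-y|<b}f(y').
\]
The probability density $q$ is log-concave, and $\sqrt q$ has a square-integrable derivative. Moreover, $f_b*q\le f$, and $\int f_b\to1$ as $b\to0$ by monotone convergence. Fix $b$ with $\int f_b\ge1-2^{-8}$. We may then realize the weights as
\[
t_e=Y_e+m_eX_e,
\]
where the triples $(Y_e,m_e,X_e)$ are independent and identically distributed, $m_e\in\{0,1\}$, $\P(m_e=0)\le2^{-8}$, and $X_e$ has density $q$ and is independent of $(Y_e,m_e)$.

Fix $z\in\Z^2$, integers $\ell,J\ge1$, and $\delta>0$. For $0\le j<J$, put $\theta_e=(2^j\ell)^{-1}$ if the midpoint $\xi$ of $e$ satisfies $2^j\ell<\|\xi-z\|_\infty<2^{j+1}\ell$. Let $F$ be the set of all these edges. Then $\|\theta\|_2^2\ll J$. A \emph{crossing} is a self-avoiding path which joins a vertex of $\{\|\cdot-z\|_\infty\le\ell\}$ to a vertex of $\{\|\cdot-z\|_\infty\ge2^J\ell\}$. Let $G$ be the event that
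\[
\sum_{e\in\gamma\cap F}m_e\theta_e\ge J/2\qquad\text{for every crossing }\gamma.
\]
For each $n=2^j\ell$, a crossing contains a subpath of $n$ edges with $\theta_e=1/n$ which starts at one of the $8n$ vertices of $\{\|\cdot-z\|_\infty=n\}$. There are at most $8n\cdot4^n$ such subpaths. The probability that a given one has at least $n/2$ edges with $m_e=0$ is at most $2^n2^{-4n}$. Hence
\begin{equation}\label{eq:G}
\P(G^c)\le\sum_{n\ge\ell}8n2^{-n}\ll1/\ell.
\end{equation}

Let $p(X)=\prod_{e\in F}q(X_e)$ be the density of $X=(X_e)_{e\in F}$. Put $\tau_0=2\delta/J$ and
\begin{equation}\label{eq:omega}
\omega=\one_G\min\Bigl\{1,\frac{p(X+\tau_0\theta)}{p(X)}\Bigr\}.
\end{equation}
We have $\int(\sqrt{q(y+r)}-\sqrt{q(y)})^2\,dy\ll r^2$ for all $r$. The squared Hellinger distance is subadditive under products, so
\[
\int\bigl(p(X)-p(X+\tau_0\theta)\bigr)_+\,dX
\le\bigl\|\sqrt{p}-\sqrt{p(\cdot+\tau_0\theta)}\bigr\|_{L^2}
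\ll\tau_0\|\theta\|_2\ll\frac\delta{\sqrt J}.
\]
Together with \eqref{eq:G}, this gives
\begin{equation}\label{eq:omega-mean}
\E(1-\omega)\ll\frac1\ell+\frac\delta{\sqrt J}.
\end{equation}

\subsection{An exact shift}

It will be important that the weight $\omega$ in the next lemma does not depend on the family of paths.

\begin{lemma}\label{lem:shift}
Let $\Gamma$ be a nonempty family of crossings, let $c_\gamma\ge0$ be constants, and put
\[
S=\inf_{\gamma\in\Gamma}\Bigl(c_\gamma+\sum_{e\in\gamma\cap F}t_e\Bigr).
\]
Then $\P(S\in I+\delta)\ge\E\bigl[\omega\one_{\{S\in I\}}\bigr]$ for every Borel set $I\subset\R$.
\end{lemma}

\begin{proof}
Condition on $(Y_e,m_e)_{e\in F}$. We may assume that $G$ holds. As a function of $X\in\R^F$, the quantity $S$ is a minimum of finitely many affine functions, since there are finitely many sets $\gamma\cap F$. Fix a line $X_0+\R\theta$, and write
\[
\varphi(r)=S(X_0+r\theta),\qquad\psi(r)=p(X_0+r\theta).
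\]
The function $\varphi$ is concave and piecewise linear, and all its slopes are at least $J/2$. Therefore
\[
\sigma(r)=\varphi^{-1}(\varphi(r)+\delta)
\]
defines a piecewise linear increasing bijection of $\R$, with $r\le\sigma(r)\le r+\tau_0$. By concavity,
\[
\sigma'(r)=\frac{\varphi'(r)}{\varphi'(\sigma(r))}\ge1
\]
almost everywhere. Since $\psi$ is log-concave, we also have $\psi(\sigma(r))\ge\min\{\psi(r),\psi(r+\tau_0)\}$. A change of variables gives
\begin{align*}
\int\one_{\{\varphi(r)\in I+\delta\}}\psi(r)\,dr
&=\int\one_{\{\varphi(r)\in I\}}\psi(\sigma(r))\sigma'(r)\,dr\\
&\ge\int\one_{\{\varphi(r)\in I\}}\min\{\psi(r),\psi(r+\tau_0)\}\,dr.
\end{align*}
Now integrate over $X_0\in\theta^\perp$ and remove the conditioning.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
We may assume that $|x|$ is large. Take $z=0$ and $\ell=\lceil\|x\|_\infty^{1/2}\rceil$, and let $J$ be the largest integer with $2^J\ell\le\|x\|_\infty$. Given the weights outside $F$, the passage time $T(x)$ has the form required in Lemma~\ref{lem:shift}. By \eqref{eq:omega-mean},
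\[
\P(T(x)\in I+\delta)\ge\P(T(x)\in I)-\frac{C(1+\delta)}{\sqrt{\log|x|}}.
\]
The opposite inequality follows on replacing $I$ by its complement. For a nonzero integer $k$, the shift $\delta=m/(2|k|)$ changes the sign of $e^{2\pi ikT(x)/m}$. Hence $\E e^{2\pi ikT(x)/m}\to0$, which proves the equidistribution.
\end{proof}

\section{Proof of Theorem~\ref{thm:renewal} and Corollary~\ref{cor:eden}}\label{sec:proof2}

Theorem~\ref{thm:shift} cannot simply be summed over $x$, because the sum of its error terms is too large. We will instead apply Lemma~\ref{lem:shift} to whole blocks of vertices just ahead of the front.

\begin{proposition}\label{prop:monotone}
Fix $0<h\le1$ and $\delta>0$. Almost surely, as $t\to\infty$ in $h\N$,
\[
N(t+\delta,t+\delta+h)\ge N(t,t+h)-o(t).
\]
\end{proposition}

\begin{proof}
Fix $0<\ve<1$, and let $C_\ve$ be as in Proposition~\ref{prop:local}. We choose first $J$, and then a large integer $\ell$ provided by that proposition. Put $s=\lceil4+16\kappa\rceil2^J\ell$. By \eqref{eq:omega-mean}, and since $w=s^{2/3}$, we can arrange that
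\begin{equation}\label{eq:choice}
\E(1-\omega)\le\ve^2/C_\ve,\qquad s\ge\max\{s_*,1/\ve\},\qquad2w+1<\ell.
\end{equation}
Below, the constants $C$ do not depend on $\ve,J,\ell$, while the terms $o(t)$ may do so.

\emph{Active blocks.} Put $I=(t,t+h]$, $u=t-s$ and $A=B(u)$, and define $\rho$ by \eqref{eq:rho}. Let $\cF$ be the $\sigma$-field generated by $A$ and the weights of the edges with an endpoint in $A$. For a fixed finite set $A_0$, the event $\{B(u)=A_0\}$ depends only on the edges with an endpoint in $A_0$, and on this event so do the values of $T$ on $A_0$. Given $\cF$, the triples $(Y_e,m_e,X_e)$ of the remaining edges are thus independent and have their original law.

A \emph{block} is a square $z+[0,\ell)^2$ with $z\in\ell\Z^2$. It is \emph{active} if it contains a vertex $x$ with $|\rho(x)-s|\le\ell$. This property is $\cF$-measurable. By the choice of $s$, an active block satisfies
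\begin{equation}\label{eq:away}
|\rho-s|\le s/4\quad\text{on }z+[-2^J\ell,2^J\ell]^2.
\end{equation}
The active blocks lie in $\{|\rho-s|\le(1+2\kappa)\ell\}$. By \eqref{eq:VN}, Lemma~\ref{lem:bad} and \eqref{eq:M}, this set eventually has area $O(\ell t)$. So the number $n_t$ of active blocks eventually satisfies
\begin{equation}\label{eq:nt}
n_t\le Ct/\ell.
\end{equation}
By Lemma~\ref{lem:local} and \eqref{eq:choice}, every $s$-good vertex with $T(x)\in I$ lies in an active block. An $s$-bad vertex which lies in an active block, or which has $T(x)\in I$, is counted by $W_s(u+3s/2)$. By Lemma~\ref{lem:bad} and \eqref{eq:M}, eventually
\begin{equation}\label{eq:few-bad}
W_s(u+3s/2)\le C\ve t.
\end{equation}

\emph{Local passage times.} For a vertex $x$ in an active block, put
\[
T'(x)=\min_{y\in A\cap Q_s(x)}\bigl(T(y)+T_{Q_s(x)}(y,x)\bigr).
\]
Clearly $T'(x)\ge T(x)$. We claim that equality holds if $x$ is $s$-good. Indeed, $T(x)\le u+5s/4+w$ by \eqref{eq:upper}. Follow a path from $0$ to $x$ backwards until the first vertex $y$ which lies in $A$ or satisfies $g(y-x)\ge2s-\kappa$. If $y\notin A$, then the weight of the path is at least $u+2s-\kappa-w>T(x)+1$. If $y\in A$, then its weight is at least $T'(x)$. This proves the claim.

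For an active block with corner $z$, let $\omega_z$ be the weight \eqref{eq:omega} centred at $z$, and define
\[
\chi_z=\one_{\{\omega_z<1-\ve\}},\qquad
P_z=(1-\chi_z)\,\#\{x:T'(x)\in I\},\qquad
P_z^+=\#\{x:T'(x)\in I+\delta\},
\]
where $x$ runs over the vertices of the block. By \eqref{eq:away}, no edge of the corresponding set $F$ has an endpoint in $A$, and every self-avoiding path from $A$ to the block is a crossing. We may therefore apply Lemma~\ref{lem:shift} to each $T'(x)$, conditionally on $\cF$ and on the weights outside $F$. Together with Markov's inequality and \eqref{eq:choice}, this gives
\begin{equation}\label{eq:conditional}
\E[P_z^+\mid\cF]\ge(1-\ve)\,\E[P_z\mid\cF],\qquad\E[\chi_z\mid\cF]\le\ve/C_\ve.
\end{equation}

\emph{Concentration.} The variables $\chi_z,P_z,P_z^+$ are bounded by $\ell^2$. Given $\cF$, they depend only on the edges within distance $O(s)$ of $z$. Split the active blocks into a bounded number of classes in which these variables are conditionally independent, and apply Hoeffding's inequality to each class. Each of the sums $\sum\chi_z$, $\sum P_z$, $\sum P_z^+$ then differs from its conditional mean by at most $\sqrt{n_t}\log t$, except with probability $C_1\exp(-c_1(\log t)^2)$. Here $c_1,C_1>0$ do not depend on $t$, so these probabilities are summable over $t\in h\N$. By \eqref{eq:nt} and \eqref{eq:conditional}, almost surely,
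\begin{equation}\label{eq:concentrated}
\sum_zP_z^+\ge(1-\ve)\sum_zP_z-o(t),\qquad\sum_z\chi_z\le\frac{C\ve t}{C_\ve\ell}+o(t).
\end{equation}

Let $U$ be the closure of the union of the active blocks with $\chi_z=1$. Then $\Vol(U^\ell)\le C\ell^2\sum_z\chi_z$. Since Proposition~\ref{prop:local} holds for all closed sets simultaneously, it gives $N_U(t,t+h)\le C\ve t+o(t)$. Using \eqref{eq:few-bad} and the equality $T'=T$ at good vertices, we obtain
\[
\sum_zP_z\ge N(t,t+h)-C\ve t-o(t),\qquad
N(t+\delta,t+\delta+h)\ge\sum_zP_z^+-C\ve t.
\]
Combining these bounds with \eqref{eq:concentrated} and \eqref{eq:M} yields
\[
N(t+\delta,t+\delta+h)\ge N(t,t+h)-C\ve t-o(t).
\]
Finally, let $\ve\to0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:renewal}]
Fix $0<h\le1$ and an integer $m\ge1/h$. Apply Proposition~\ref{prop:monotone} with $\delta=h,2h,\dots,mh$ and average. Almost surely, as $t\to\infty$ in $h\N$,
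\[
\frac{N(t-mh,t)}m-o(t)\le N(t,t+h)\le\frac{N(t,t+mh)}m+o(t).
\]
By Theorem~\ref{thm:windows}, both outer terms equal $2vht\bigl(1+O((mh)^{-1/20})\bigr)+o(t)$. Letting $m\to\infty$, we see that $N(t,t+h)/t\to2vh$ along $h\N$.

Almost surely, this holds for $h=1/k$ and all $k\in\N$ simultaneously. For arbitrary $h>0$ and $t$, the interval $(t,t+h]$ contains at least $kh-2$ of the intervals $(j/k,(j+1)/k]$, and it is covered by at most $kh+2$ of them. Hence every limit point of $N(t,t+h)/t$ lies within $4v/k$ of $2vh$. Letting $k\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eden}]
For exponential weights of mean one, $N(t)-1$ is a counting process with intensity $\#\partial B(t)$. By the usual time change, there is a Poisson process $\Pi$ of rate one with
\[
N(t)=1+\Pi(L(t)),\qquad L(t)=\int_0^t\#\partial B(\tau)\,d\tau.
\]
Chernoff's bound and the Borel--Cantelli lemma show that, almost surely, for all large $n$,
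\[
|\Pi(y+r)-\Pi(y)-r|\le n^{3/4}\qquad(0\le y\le n^3,\ 0\le r\le n\log n).
\]
Fix $0<h\le1$. By Theorem~\ref{thm:boundary}, we may apply this with $n=\lceil t\rceil$, $y=L(t)$ and $r=L(t+h)-L(t)$. Thus
\[
N(t,t+h)=\int_t^{t+h}\#\partial B(\tau)\,d\tau+o(t).
\]
Adding a vertex changes the size of the boundary by at most $4$. Therefore $|\#\partial B(\tau)-\#\partial B(t)|\le4N(t,t+h)$ for $t\le\tau\le t+h$, and Theorem~\ref{thm:renewal} gives
\[
\limsup_{t\to\infty}\Bigl|\frac{\#\partial B(t)}t-2v\Bigr|\le8vh.
\]
Letting $h\to0$ proves the first assertion. By \eqref{eq:shape}, the $n$th vertex is reached at a time asymptotic to $\sqrt{n/v}$, and the second assertion follows.
\end{proof}

\section{Some problems}

The dimension enters the proof of Theorem~\ref{thm:renewal} through the estimate $\|\theta\|_2^2\ll J$, which fails for $d\ge3$. We expect that the conclusion remains true.

\begin{conjecture}
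Let $d\ge3$, and assume \eqref{eq:assumption} and \eqref{eq:density}. Then \eqref{eq:blackwell} holds almost surely for every fixed $h>0$.
\end{conjecture}

The result of \cite{DHL} for most times requires much less than an exponential moment. It would be interesting to prove Theorem~\ref{thm:boundary} under the same weak condition. Our argument would then need a substitute for Theorem~\ref{thm:KA} for heavy-tailed weights.

For integer weights, Theorem~\ref{thm:windows} shows that the sphere $\{x:T(x)=n\}$ has $O(n^{d-1})$ vertices. One may ask when its size is asymptotic to $dvn^{d-1}$. Lastly, one may ask whether $\#\partial B(t)/t^{d-1}$ converges for general continuous weights, as it does for the planar Eden model.

\begin{thebibliography}{99}

\bibitem{Alexander} K.~S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. \textbf{25} (1997), 30--55.

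\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson, \emph{50 years of first-passage percolation}, University Lecture Series 68, Amer. Math. Soc., 2017.

\bibitem{BC} E. Bates and S. Chatterjee, \emph{Fluctuation lower bounds in planar random growth models}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020).

\bibitem{Blackwell} D. Blackwell, \emph{A renewal theorem}, Duke Math. J. \textbf{15} (1948), 145--150.

\bibitem{Bouch} G. Bouch, \emph{The expected perimeter in Eden and related growth processes}, J. Math. Phys. \textbf{56} (2015).

\bibitem{Chatterjee} S. Chatterjee, \emph{A general method for lower bounds on fluctuations of random variables}, Ann. Probab. \textbf{47} (2019).

\bibitem{CD} J.~T. Cox and R. Durrett, \emph{Some limit theorems for percolation processes with necessary and sufficient conditions}, Ann. Probab. \textbf{9} (1981), 583--603.

\bibitem{DHHX} M. Damron, J. Hanson, C. Houdr\'e and C. Xu, \emph{Lower bounds for fluctuations in first-passage percolation for general distributions}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56} (2020).

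\bibitem{DHL} M. Damron, J. Hanson and W.-K. Lam, \emph{The size of the boundary in first-passage percolation}, Ann. Appl. Probab. \textbf{28} (2018), 3184--3214.

\bibitem{Eden} M. Eden, \emph{A two-dimensional growth process}, Proc. Fourth Berkeley Sympos. Math. Statist. Probab., Vol. IV, 1961, 223--239.

\bibitem{Elboim} D. Elboim, \emph{Small ball probabilities for the passage time in planar first-passage percolation}, arXiv preprint, 2024.

\bibitem{Kesten86} H. Kesten, \emph{Aspects of first passage percolation}, Lecture Notes in Math. 1180, Springer, 1986, 125--264.

\bibitem{Kesten93} H. Kesten, \emph{On the speed of convergence in first-passage percolation}, Ann. Appl. Probab. \textbf{3} (1993), 296--338.

\bibitem{Kneser} M. Kneser, \emph{\"Uber den Rand von Parallelk\"orpern}, Math. Nachr. \textbf{5} (1951), 241--251.

\bibitem{PP} R. Pemantle and Y. Peres, \emph{Planar first-passage percolation times are not tight}, in: Probability and Phase Transition, Kluwer, 1994, 261--264.

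\bibitem{Pfister} C.-E. Pfister, \emph{On the symmetry of the Gibbs states in two dimensional lattice systems}, Comm. Math. Phys. \textbf{79} (1981), 181--188.

\bibitem{Richardson} D. Richardson, \emph{Random growth in a tessellation}, Proc. Cambridge Philos. Soc. \textbf{74} (1973), 515--528.

\end{thebibliography}

\end{document}
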